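\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\De}{\Delta}
\newcommand{\vac}{\Delta(\emptyset)}
\newcommand{\slehat}{\widehat{\mathfrak{sl}}_e}
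\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\mmod}{\operatorname{-mod}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large\bf The highest weight categorifications of Fock space}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
We classify the highest weight categorifications over $\C$ of a level $\ell$ Fock space for $\slehat$, assuming no deformation, grading or duality. When $e=2$, category $\cO$ for the cyclotomic rational Cherednik algebras is one member of a family of dimension $\lfloor \ell/2\rfloor$. The members correspond to the elements of square zero in $\C[y]/(y^\ell)$, except that in level two the elements $y/n$, for $n$ a nonzero integer, do not occur. When $e\geq 3$ there is only category $\cO$. It follows that, unless $e=\ell=2$, Rouquier's formula for the decomposition numbers holds in every such categorification.
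\end{quote}}

\section{Introduction}

Categorical actions of Lie algebras owe much of their usefulness to rigidity. A simple integrable module has just one minimal categorification \cite{CR,Ro2}, and there is a similar theorem for tensor products \cite{LW}, so two categories can often be identified by checking a few axioms. The categories $\cO$ of cyclotomic rational Cherednik algebras \cite{GGOR} categorify a different representation, a higher level Fock space. One would like to recognize them in the same way; Losev raises this problem in \cite[\S 9.2]{Lo1}.

Webster \cite[Thm.~A]{We1} identified these categories $\cO$ with the modules over a diagrammatic algebra $T^\vartheta$, and deduced Rouquier's conjecture on their decomposition numbers. His proof rests on a uniqueness theorem \cite[Thm.~2.3]{We1} which asks for a good deal more than an action and a highest weight structure. It needs a generically semisimple deformation, a duality and a faithfulness property of the Knizhnik--Zamolodchikov functor. At $q=-1$ it also needs a condition on a permutation module.

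Here we drop all of these hypotheses and find out which categories remain. By a {\bf Fock categorification} we mean a highest weight category over $\C$, whose poset is the set of $\ell$-multipartitions in weighted dominance order, with a categorical action of $\slehat$ that adds and removes boxes on standard objects (Definition~\ref{def:Fock}).

\begin{itheorem}\label{main}
Fix a level $\ell\geq 1$ and any weighting $\vartheta$.
\begin{enumerate}
\item For $e=2$, a Fock categorification $\cC$ has an invariant $f(\cC)\in\C[y]/(y^\ell)$, which gives a bijection from the set of equivalence classes onto
\[
\begin{cases}
\{f\mid f^2=0\} & \text{if }\ell\neq 2,\\
\{ty\mid t\in \C,\ t\neq 1/n\text{ for all nonzero }n\in\Z\} & \text{if }\ell=2.
\end{cases}
\]
The category $T^\vartheta\mmod$ has invariant $0$.
\item For $e\geq 3$, every Fock categorification is equivalent to $T^\vartheta\mmod$.
\end{enumerate}
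\end{itheorem}

Part (1) is the heart of the paper; part (2) falls out of the preparation for it. In particular, at $q=-1$ the hoped-for uniqueness is false in every level $\ell\geq 2$. The new categories have the same cyclotomic Hecke algebras as quotients, and they can differ from category $\cO$ even as abelian categories (Example~\ref{ex:level2}). Nevertheless, they share its main numerical and homological properties.

\begin{itheorem}\label{consequences}
Let $\cC$ be a Fock categorification.
\begin{enumerate}
\item The decomposition numbers of $\cC$ are those of $T^\vartheta$, and so are given by Uglov's canonical basis \cite{Ugl}, except possibly when $e=\ell=2$ and $f(\cC)=ty$ for a nonzero algebraic number $t$.
\item The functor from $\cC$ to modules over cyclotomic Hecke algebras is faithful on standardly filtered objects and fully faithful on projectives.
\item If $L$ is a simple object of degree $n$ killed by all the restriction functors, then $\Ext^j(L,\De(\la))=0$ for all $\la$ and all $j<n-\lfloor n/e\rfloor$.
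\end{enumerate}
\end{itheorem}

We do not know whether the exception in (1) is necessary.

The closest earlier results, besides \cite{We1}, are the uniqueness theorems of Rouquier \cite{Ro1}, of Rouquier, Shan, Varagnolo and Vasserot \cite{RSVV}, of Losev \cite{Lo2} and of Elias and Losev \cite{EL}. All of them take a deformation as part of the data. Theorems without deformations are known for tensor product categorifications \cite{LW,BLW,Wan}, but the categories above are not of that kind. The equivalence of \cite{We1} has since been proved directly \cite{We2} and carried over to $G(\ell,p,n)$ \cite{LeW}, by methods special to Cherednik algebras.

We borrow several ideas from these papers. Testing faithfulness by moving along a Weyl group orbit, and enlarging the Hecke quotient by projectives of low degree, are both due to Losev \cite{Lo2}. Two-parameter deformations come from \cite{RSVV}. Our argument begins by comparing the two far ends of an orbit, which gives Theorem~\ref{consequences}(2,3) from the axioms alone (Section~\ref{sec:vanishing}). This shows that a Fock categorification is determined in degree two (Section~\ref{sec:comparison}), where we find the invariant $f$ (Section~\ref{sec:invariant}). We then construct deformations, rather than assuming them (Section~\ref{sec:deformations}), and use them to decide which invariants occur. Level two requires a separate argument (Section~\ref{sec:level2}).

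\section{Fock categorifications}

\subsection{Multipartitions and the Weyl group}

Fix $e\geq 2$. A {\bf weighting} consists of integers $s_1,\dots,s_\ell$ and real numbers $\kappa\neq0$ and $\vartheta_1,\dots,\vartheta_\ell$, with $\vartheta_m-\vartheta_{m'}\notin\kappa\Z$ for $m\neq m'$. The box $b$ in row $r$ and column $c$ of component $m$ has {\bf residue} $\res b=s_m+c-r\in\Z/e\Z$ and {\bf position} $x(b)=\vartheta_m+\kappa(c-r)$. For multipartitions of the same size, we write $\la\geq\mu$ if, for each residue $i$ and each $a\in\R$, there are at least as many $i$-boxes to the left of $a$ in $\la$ as in $\mu$. This is the {\bf weighted dominance order} of \cite{We1}. The Uglov weighting of a charge satisfies our genericity condition after a small perturbation, which does not change the order.

Put $\Lambda=\sum_m\Lambda_{s_m}$ and
\[
\wt\la=\Lambda-\sum_{b\in\la}\al_{\res b},\qquad \bc(\la)=-\sum_{b\in\la}x(b)\,\al_{\res b}.
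\]
For $d$ in the real span of the simple roots, $d>0$ means that $d$ is nonzero with non-negative coordinates. If $\la>\mu$, then $\wt\la=\wt\mu$ and $\bc(\la)>\bc(\mu)$.

Record component $m$ of $\la$ on an abacus, with beads at the integers $s_m+\la^{(m)}_r-r+1$. The affine Weyl group $W$ permutes $\Z$, and so acts on multipartitions. Its generator $\sigma_i$ adds all addable $i$-boxes and removes all removable ones. For a real root $\beta=\pm(\al_j+\dots+\al_{k-1})$, consider the pairs of places $(j+ne,k+ne)$, $n\in\Z$, on all $\ell$ abaci. Let $v_\beta(\la)$ be the smaller of the number of pairs reading (bead, gap) and the number reading (gap, bead). Then $v_{w\beta}(w\la)=v_\beta(\la)$. Put $N(\la)=\sum_{\beta>0}v_\beta(\la)$.

\begin{lemma}\label{lem:comb}\hfill
\begin{enumerate}
\item If $\wt\la=\wt\mu$, then $\bc(w\la)-\bc(w\mu)=w(\bc(\la)-\bc(\mu))$ for all $w\in W$.
\item If $\wt\la$ is dominant and $|\la|=n$, then $N(\la)$ is the number of hooks of $\la$ whose length is not divisible by $e$. In particular $N(\la)\geq n-\lfloor n/e\rfloor$.
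\end{enumerate}
\end{lemma}
\begin{proof}
If a component has $n_k$ boxes on its $k$th diagonal, the number of addable minus removable boxes on that diagonal is $\delta_{k,0}+n_{k-1}+n_{k+1}-2n_k$. Multiply by the position of the diagonal, and sum over all diagonals of residue $i$. We find that $\bc(\sigma_i\la)-\sigma_i\bc(\la)$ depends only on $\wt\la$, which gives (1).

For $\beta>0$, the number of pairs (bead, gap) minus the number of pairs (gap, bead) telescopes to $\langle\wt\la,\beta^\vee\rangle\geq0$. So $v_\beta(\la)$ counts pairs (gap, bead), that is, hooks. The number of hooks of length divisible by $e$ is the sum of the $e$-weights of the components, which is at most $n/e$.
\end{proof}

\subsection{The definition}

A categorical action means an integrable $2$-representation in the sense of \cite{Ro2}, with the Khovanov--Lauda--Rouquier (KLR) relations of the $e$-cycle used in \cite{We1} and with nilpotent dots. The functors $E_i$ and $F_i$ are exact and biadjoint. We put $E=\bigoplus E_i$ and $F=\bigoplus F_i$.

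\begin{definition}\label{def:Fock}
A {\bf Fock categorification} is a sum $\cC=\bigoplus_{n\geq0}\cC_n$ of highest weight categories over $\C$, where the poset of $\cC_n$ is the set of $\ell$-multipartitions of $n$ in weighted dominance order, with a categorical $\slehat$-action such that:
\begin{itemize}
\item the standard object $\De(\la)$ has weight $\wt\la$;
\item the objects $F_i\De(\la)$ and $E_i\De(\la)$ have standard filtrations, with one factor for each way of adding, respectively removing, an $i$-box.
\end{itemize}
An {\bf equivalence} is a strongly equivariant equivalence preserving labels.
\end{definition}

The category of finite dimensional ungraded $T^\vartheta$-modules is an example \cite[\S 5.1]{We1}. If $\cC$ is a Fock categorification then so is $\cC^\op$, by adjunction.

We write $L(\la),P(\la),\nabla(\la)$ for simple, projective and costandard objects, and $\cC^\De,\cC^\nabla$ for the categories of standardly and costandardly filtered objects. A subobject of an object of $\cC^\De$ is {\bf admissible} if the quotient lies in $\cC^\De$. A simple object is {\bf singular} if $E$ kills it. Each interval in the poset has a highest weight subquotient. Its derived category is the triangulated subcategory of $D^b(\cC)$ generated by the standard objects in the interval.

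Let $Q_n=F^n\vac$, a projective and injective object. By \cite[Cor.~5.7]{Ro2} and \cite{KK}, $\End(Q_n)^\op$ is the cyclotomic KLR algebra $H_n$ of weight $\Lambda$, and
\[
\pi=\Hom(Q_n,-)\colon\cC_n\to H_n\mmod
\]
is a strongly equivariant quotient functor. Note that $H_n$ does not depend on $\cC$. The multiplicities $(Q_n:\De(\la))$ and $(Q_n:\nabla(\la))$ both count standard tableaux of shape $\la$.

\subsection{Families}

On objects of weight $\omega$, with $k=\langle\omega,\al_i^\vee\rangle$, let $\Theta_i$ be the Rickard complex whose term in cohomological degree $r\geq0$ is $F_i^{(k+r)}E_i^{(r)}$ if $k\geq0$, and $E_i^{(-k+r)}F_i^{(r)}$ if $k\leq0$. Up to shift it is the inverse of the complex in \cite{CR}, and it gives an equivalence $D^b(\cC_\omega)\to D^b(\cC_{\sigma_i\omega})$.

An {\bf $i$-family} consists of all multipartitions with given boxes of residue other than $i$. Its members are obtained from the smallest one by adding a subset $A$ of its $m$ addable $i$-boxes. The family is an interval, and its subquotient is a basic highest weight $\mathfrak{sl}_2$-categorification in the sense of \cite{Lo1}. We need Losev's theorem that the Rickard complex realizes Ringel duality there \cite[Prop.~7.3]{Lo1}; see also \cite[\S 5.4]{We1}. In our normalization, it says that in this subquotient
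\begin{equation}\label{eq:Losev}
\Theta_i\De(A)\cong\nabla(A^c)[-\min(|A|,|A^c|)].
\end{equation}

\begin{lemma}\label{lem:family}
Let $\nu$ be a multipartition.
\begin{enumerate}
\item There is a morphism $\De(\sigma_i\nu)[-v_{\al_i}(\nu)]\to\Theta_i\De(\nu)$ whose cone lies in the triangulated subcategory generated by the $\De(\sigma_i\nu')$ with $\nu'>\nu$ in the $i$-family of $\nu$.
\item Let $b_1,\dots,b_k$ be the addable $i$-boxes of $\nu$ from left to right, and let $M_r\subset F_i\De(\nu)$ be the admissible subobject with factors $\De(\nu+b_1),\dots,\De(\nu+b_r)$. The dot $y$ on $F_i\De(\nu)$ satisfies $y^{k-1}\neq0$. If $X$ is filtered by standard objects in the family, then a map $X\to F_i\De(\nu)$ lands in $M_r$ if and only if it is killed by $y^r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both claims can be checked in the subquotient. For (1), use \eqref{eq:Losev} and the map $\De(A^c)\to\nabla(A^c)$, noting that complementation reverses the order.

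For (2), we first show that $E_i^{|A|}$ kills no nonzero subobject of $\De(A)$. Otherwise, applying a power of $E_i$, we find a simple object $L$ killed by $E_i$ and a nonzero map $L\to\De(A')$ with $0<|A'|\leq m/2$. This is impossible, since $\Theta_iL$ lies in degree $0$ and $\Theta_i\De(A')$ in degree $|A'|$.

As $E_i^{(|A|)}\De(A)$ is simple, $\De(A)$ has exactly one composition factor not killed by $E_i^{|A|}$, and this is its socle. Take the quotient of each weight category by the objects killed by the corresponding power of $E_i$. There $\De(A)$ is simple, so $y^{k-1}\neq0$ by \cite[Prop.~5.20]{CR}. Hence each map $M_{r+1}/M_r\to M_r/M_{r-1}$ induced by $y$ is nonzero on the socle, and so injective. Thus $M_r=\ker y^r$ in the subquotient.
\end{proof}

\section{A vanishing theorem}\label{sec:vanishing}

\subsection{Opposite chambers}

The affine Weyl group has no longest element, but a long translation is an adequate substitute. Fix a dominant weight $\omega$. Let $D$ be the finite set consisting of the differences $\bc(\la)-\bc(\mu)$ and the roots $\beta$ with $v_\beta(\la)\neq0$, for $\la,\mu$ of weight $\omega$. Choose $\gamma$ in the root lattice so that, for all $d\in D\setminus\R\delta$, the number $|(\gamma,d)|$ exceeds the absolute value of every coordinate of $d$. Let $w_\pm\in W$ be the translations acting by $w_\pm d=d\mp(\gamma,d)\delta$, and put $\phi(\la)=(\gamma,\bc(\la))$. By Lemma~\ref{lem:comb},
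\begin{equation}\label{eq:phi}
\phi(\la)>\phi(\mu)\quad\Longrightarrow\quad \bc(w_-\la)>\bc(w_-\mu)\ \text{ and }\ \bc(w_+\la)<\bc(w_+\mu).
\end{equation}

Write $\cC^\pm=\cC_{w_\pm\omega}$ and $\De^\pm(\la)=\De(w_\pm\la)$. Let $\cD^\pm_{>a}$ be the triangulated subcategory generated by the $\De^\pm(\mu)$ with $\phi(\mu)>a$. Finally, let $\Theta\colon D^b(\cC^-)\to D^b(\cC^+)$ be the composite of the $\Theta_i$ along a reduced word for $w=w_+w_-^{-1}$.

\begin{proposition}\label{prop:chambers}
Let $\la,\mu$ have weight $\omega$.
\begin{enumerate}
\item There is a morphism $\De^+(\la)[-N(\la)]\to\Theta\De^-(\la)$ with cone in $\cD^+_{>\phi(\la)}$. Moreover $\Theta\cD^-_{>a}=\cD^+_{>a}$ for all $a$.
\item The complex $\RHom(\De^+(\mu),\Theta\De^-(\la))$ vanishes unless $\phi(\mu)=\phi(\la)$.
\item The cohomology of $\Theta\De^-(\la)$ lies in degrees $\geq N(\la)$.
\end{enumerate}
\end{proposition}
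\begin{proof}
Apply Lemma~\ref{lem:family}(1) at each letter of the word and compose the morphisms. The total shift is the sum of $v_\beta(\la)$ over the roots with $w_-\beta>0>w_+\beta$. Every root in $D$ is of this kind up to sign, so the shift is $N(\la)$.

In Lemma~\ref{lem:family}(1), the vector $\bc(\nu')-\bc(\nu)$ is a positive multiple of $\al_i$. So if $\De^+(\mu)$ contributes to the cone, then $d=\bc(w_-\mu)-\bc(w_-\la)$ is a nonzero, non-negative combination of the positive roots which $w$ makes negative. Thus $d>0>wd$. In particular $d\notin\R\delta$, so $\phi(\mu)\neq\phi(\la)$, and \eqref{eq:phi} forces $\phi(\mu)>\phi(\la)$. The second claim of (1) follows by descending induction on $a$.

Suppose $\phi(\mu)>\phi(\la)$. Then $\De^+(\mu)\in\Theta\cD^-_{>\phi(\la)}$, and $\RHom(\cD^-_{>\phi(\la)},\De^-(\la))=0$ by \eqref{eq:phi}. Suppose instead $\phi(\mu)\leq\phi(\la)$. Then $\RHom(\De^+(\mu),\cD^+_{>\phi(\la)})=0$ by \eqref{eq:phi}, so
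\[
\RHom(\De^+(\mu),\Theta\De^-(\la))\cong\RHom(\De^+(\mu),\De^+(\la))[-N(\la)].
\]
This is zero if $\phi(\mu)<\phi(\la)$, which proves (2). In every case the complex lies in degrees $\geq N(\la)$. Since projectives are standardly filtered, (3) follows.
\end{proof}

\begin{theorem}\label{thm:vanishing}
Let $L$ be a singular simple object of weight $\omega$, and let $X\in\cC^\De$. Then $\Ext^j(L,X)=0$ for $j<\min\{N(\la)\mid\wt\la=\omega\}$.
\end{theorem}
\begin{proof}
The weight $\omega$ is dominant, and $[L]$ generates a simple module of highest weight $\omega$ in the Grothendieck group. Let $L^\pm\in\cC^\pm$ be obtained from $L$ by the divided powers which produce the extremal vectors of weights $w_\pm\omega$. At every extremal weight and for every $i$, such an object is killed by $E_i$ or by $F_i$, according to the sign of the weight. So $\Theta_i$ acts on it by a single divided power. It follows that $L^\pm$ are simple, that $\Theta L^-\cong L^+$, and that $L$ is recovered from either of them by divided powers.

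By adjunction, $\Ext^j(L,X)\cong\Ext^j(L^-,X')$ for some standardly filtered $X'\in\cC^-$. But $\Ext^j(L^-,\De^-(\la))\cong\Hom(L^+,\Theta\De^-(\la)[j])$, which vanishes for $j<N(\la)$.
\end{proof}

With Lemma~\ref{lem:comb}(2), this proves Theorem~\ref{consequences}(3).

\subsection{Faithfulness and exactness}

\begin{corollary}\label{cor:faithful}\hfill
\begin{enumerate}
\item The functor $\pi$ kills no nonzero subobject of an object of $\cC^\De$, and no nonzero quotient of an object of $\cC^\nabla$.
\item Every projective in $\cC_n$ is an admissible subobject of a sum of copies of $Q_n$.
\item The functor $\pi$ is fully faithful on projectives.
\end{enumerate}
\end{corollary}
\begin{proof}
Suppose a nonzero subobject of $X\in\cC_n^\De$ is killed by $E^n$. Applying the largest power of $E$ which does not kill it, we find a singular simple subobject of a standardly filtered object in positive degree. This contradicts Theorem~\ref{thm:vanishing}. The rest of (1) follows by passing to $\cC^\op$.

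Thus objects of $\cC_n^\De$ embed in sums of copies of $Q_n$, and costandard objects are quotients of such sums. Let $P$ be projective, and let $\iota\colon P\to Q_n^{\oplus k}$ be given by a basis of $\Hom(P,Q_n)$; it is injective. Any map $P\to\nabla(\la)$ lifts to a sum of copies of $Q_n$, so it factors through $\iota$. Hence $\Ext^1(\operatorname{coker}\iota,\nabla(\la))=0$, proving (2).

Embedding the cokernel in turn, we write $P$ as the kernel of a map between sums of copies of $Q_n$. Since $Q_n$ is injective and satisfies (1), the functor $\pi$ is bijective on maps into $Q_n$. This gives (3).
\end{proof}

This proves Theorem~\ref{consequences}(2). It also lets us check exactness by counting.

\begin{lemma}\label{lem:count}
Let $\Phi$ be a left exact functor from $\cC_n$ to an abelian category whose objects have finite length. Suppose that
\[
\len\Phi(Q_n)\geq\sum_\la(Q_n:\De(\la))\len\Phi\De(\la).
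\]
Then equality holds, and $\Phi$ is exact on $\cC_n^\De$.
\end{lemma}
\begin{proof}
For $X\in\cC_n^\De$ put $d(X)=\sum_\la(X:\De(\la))\len\Phi\De(\la)-\len\Phi(X)$. For a short exact sequence $0\to X'\to X\to X''\to0$ in $\cC_n^\De$ we have $d(X)\geq d(X')+d(X'')$, with equality exactly when $\Phi$ preserves the sequence. In particular $d\geq0$, so $d(Q_n)=0$. By Corollary~\ref{cor:faithful}(2), $d$ vanishes on projectives. Every object of $\cC_n^\De$ is a quotient of a projective by an admissible subobject, so $d=0$.
\end{proof}

\section{Comparison of categorifications}\label{sec:comparison}

Let $\cC,\cC'$ be Fock categorifications for the same weighting. We say that they {\bf agree in degree $n$} if $\pi P(\la)\cong\pi P'(\la)$ whenever $|\la|=n$. By Corollary~\ref{cor:faithful}(3), this gives a label-preserving equivalence $\cC_n\cong\cC_n'$ commuting with $\pi$. If they agree in all degrees, their projectives form the same sub-$2$-representation of $\bigoplus H_n\mmod$, so $\cC$ and $\cC'$ are equivalent.

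\begin{proposition}\label{prop:compare}
Suppose that $\cC$ and $\cC'$ agree in degree $n-1$, and let $P$ be a projective generator of $\cC_{n-1}=\cC'_{n-1}$. Let $Y\in\cC_n$ and $Y'\in\cC'_n$ be projectives with $\pi Y\cong\pi Y'$. Assume that $\Ext^1(L,\cC^\De)=0$ for all singular $L\in\cC_n$ with $\Hom(Y,L)=0$, and likewise in $\cC'$. Then $\cC$ and $\cC'$ agree in degree $n$.
\end{proposition}
\begin{proof}
Using $\pi$, identify the opposite endomorphism algebras of $FP\oplus Y$ and $FP\oplus Y'$ with one algebra $B$. Let $\rho,\rho'$ be the resulting quotient functors to $B\mmod$. The right exact functors $\rho F_i$ and $\rho'F_i$ agree on projectives, so they are isomorphic, compatibly with the dot. If $\epsilon_j\in B$ is the idempotent of $F_jP$, then $\epsilon_j\rho(X)=\Hom(P,E_jX)$, and similarly for $\rho'$.

{\bf Standard objects match.} Fix $\nu$ of size $n-1$ and a residue $i$, and let $M_r,M'_r$ be the filtrations of $F_i\De(\nu)$ in the two categories. We claim that $E_jM_r=E_jM_r'$ inside the object $E_jF_i\De(\nu)$ of $\cC_{n-1}$. By symmetry, one inclusion is enough.

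If $j\neq i$, each standard factor of $E_jM_r$ has more $i$-boxes weakly left of $b_r$ than each factor of $E_jF_i\De(\nu)/E_jM'_r$. So there are no nonzero maps from the first object to the second. If $j=i$, the inclusion of $E_iM_r$ is killed by $y^r$. By adjunction in $\cC'$ and Lemma~\ref{lem:family}(2), it lands in $E_iM_r'$. This proves the claim.

So the image of $\rho M_r$ in $\rho'(F_i\De(\nu)/M_r')$ is killed by every $\epsilon_j$. It is zero by Corollary~\ref{cor:faithful}(1). By symmetry $\rho M_r=\rho'M_r'$, and hence $\rho\De(\la)\cong\rho'\De'(\la)$ for all $\la$.

{\bf Extensions match.} Let $\rho'_*$ be the right adjoint of $\rho'$, and put $\Phi=\rho'_*\rho$. The simple objects killed by $\rho'$ have no $\Hom$ or $\Ext^1$ to standardly filtered objects, so $X\cong\rho'_*\rho'X$ for all such objects $X$. Thus $\Phi\De(\la)\cong\De'(\la)$ and $\Phi Q_n\cong Q'_n$. By Lemma~\ref{lem:count}, $\Phi$ is an exact functor $\cC_n^\De\to(\cC'_n)^\De$. Exchanging the two categories gives an exact inverse. The projectives are the projective objects of these exact categories, so $\Phi P(\la)\cong P'(\la)$. Finally, $\Phi$ commutes with $\pi$.
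\end{proof}

\begin{corollary}\label{cor:degree2}
If $e\geq3$, any two Fock categorifications are equivalent. If $e=2$, they agree in degrees $0$ and $1$, and they are equivalent if they agree in degree $2$.
\end{corollary}
\begin{proof}
The algebra $H_1$ is a product of truncated polynomial rings, with exactly $\ell$ indecomposable modules. By Corollary~\ref{cor:faithful}(3), all of them are images of projectives. So for $n=1$ we can take $Y,Y'$ to be projective generators. Whenever $n-\lfloor n/e\rfloor\geq2$, Theorem~\ref{thm:vanishing} lets us take $Y=Y'=0$. This covers all $n\geq2$ except $n=e=2$.
\end{proof}

In particular, Theorem~\ref{main}(2) holds.

\section{The invariant}\label{sec:invariant}

From now on $e=2$. Let $\ell_i$ be the number of components with $s_m\equiv i$. After shifting all residues if necessary, we assume $\ell_1\geq1$.

\subsection{Two reflected blocks}

Let $\omega=\Lambda-\al_0-\al_1$. A multipartition of this weight is either a {\bf pair} of single boxes, or an {\bf $i$-domino}, with both boxes in one component having $s_m\equiv i$. We have $N=1$ on dominoes. All other multipartitions of $2$ with dominant weight have $N=2$, so $\omega$ is the only weight at which Theorem~\ref{thm:vanishing} falls short.

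Take $w_-=(\sigma_1\sigma_0)^k$ and $w_+=w_-^{-1}$ with $k\gg0$. The reduced word for $w_+w_-^{-1}$ passes through the weights $\dots,\sigma_0\omega,\omega,\sigma_1\omega,\dots$. On our multipartitions $v_\beta=0$ unless $\pm\beta$ is simple. So all steps but the two shown are exact equivalences preserving standard objects. We may therefore use Proposition~\ref{prop:chambers} with
\[
\cC^-=\cC_{\sigma_0\omega},\qquad\cC^+=\cC_{\sigma_1\omega},\qquad\Theta=\Theta_1\Theta_0,
\]
transporting the orders from $w_\pm\omega$.

Up to a scalar, $\phi$ is the difference between the positions of the two boxes. It takes two values on dominoes, each of them once in each component and never on a pair. This divides the dominoes into two {\bf classes} of size $\ell$, which are intervals. We call them {\bf upper} and {\bf lower} according to their places in $\cC^-$; in $\cC^+$ these places are reversed. Within a class the values of $\bc$ differ by nonzero multiples of $\delta$, and we call the domino with the least value the {\bf last} one.

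Consider the projective-injective objects
\[
Q_{10}=F_0F_1\vac,\qquad Q^-=F_0F_1F_0^{(\ell_0)}\vac,\qquad G^-=F_0^{(\ell_0+1)}F_1\vac,
\]
and define $Q_{01},Q^+,G^+$ by exchanging $0$ and $1$. Their standard filtrations are multiplicity free. The labels are the pairs and $1$-dominoes for $Q_{10}$ and $G^-$, the pairs and $0$-dominoes for $Q_{01}$ and $G^+$, and all the dominoes for $Q^\pm$. By adjunction, each of these objects $X$ has $\dim\Hom(X,\De)=(X:\De)$ for every standard $\De$. If $\ell_0=0$, then $Q_{01}=G^+=0$ and $Q^-=G^-$.

In weight $\omega$, let $y_0,y_1$ be the dots on the two strands, let $\psi$ be the crossing, and put $u=y_0-y_1$. The dots are central and $\psi^2=\pm u^2$. The cyclotomic relations give
\[
\End(Q_{01})=\C[y_0,y_1]/(y_0^{\ell_0},y_1^{\ell_1}u^2),\qquad
\End(Q_{10})=\C[y_0,y_1]/(y_1^{\ell_1},y_0^{\ell_0}u^2),
\]
and the maps in either direction form $\psi\cdot\C[y_0,y_1]/(y_0^{\ell_0},y_1^{\ell_1})$. Let $Z$ be the complex $Q_{01}\xrightarrow{\psi}Q_{10}$ in degrees $0$ and $1$.

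\begin{lemma}\label{lem:Z}
We have
\[
\Theta_0Q^-\cong Z,\quad \Theta_0G^-\cong Q_{10}[-1],\quad \Theta_1Z\cong Q^+[-1],\quad \Theta_1Q_{01}\cong G^+[-1].
\]
The module $\pi(Q^-\oplus G^-)$ is a projective generator in its weight, and
\[
\End(Q^-)=\Gamma:=\C[y_0,y_1]/(y_0^{\ell_0}y_1^{\ell_1},u^2),\qquad \Hom(G^-,Q^-)=\Gamma/(y_1^{\ell_1}).
\]
\end{lemma}
\begin{proof}
Each of $\Theta_0Q^-$, $\Theta_0G^-$, $\Theta_1^{-1}Q^+$ and $\Theta_1^{-1}G^+$ is a two-term complex $C$ of sums of $Q_{01}$ and $Q_{10}$, with $\Hom(C,C[1])=0$. When $C$ is minimal its terms have no common summand, since the identity of that summand would not be null-homotopic. So the terms are determined by the class of $C$. Up to sign, these classes are $[Q_{01}]-[Q_{10}]$, $[Q_{10}]$, $[Q_{01}]-[Q_{10}]$ and $[Q_{01}]$. In the first and third cases, $\Hom(C,C[1])=0$ forces the differential to be $\psi$ times a unit. This gives the four isomorphisms.

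The complexes $Z$ and $Q_{10}$ generate the perfect complexes in weight $\omega$, which proves the second claim. A chain map $Z\to Z$ is a pair of polynomials agreeing modulo $(y_0^{\ell_0},y_1^{\ell_1})$, so it comes from a single polynomial. The polynomial $y_0^{\ell_0}y_1^{\ell_1}$ acts by zero and $u^2$ is null-homotopic. As $\dim\End(Q^-)=2\ell=\dim\Gamma$, there are no more relations. Finally $\Hom(Q_{10}[-1],Z)=\End(Q_{10})/(u^2)$.
\end{proof}

These identifications take place among Hecke modules, so they are the same for all $\cC$.

\subsection{The ideal}

Let $P^-\subset Q^-$ be the admissible subobject whose factors are the upper dominoes. Then
\[
J=\Hom(Q^-,P^-)
\]
is an ideal of dimension $\ell$ in $\Gamma$, which depends only on the equivalence class of $\cC$.

\begin{proposition}\label{prop:J}\hfill
\begin{enumerate}
\item There is a unique $f\in\C[y]/(y^\ell)$ such that $J$ is generated by $p=u-f(y_1)$. It satisfies $f^2=0$.
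\item We have $\pi P^-=p\cdot\pi Q^-$.
\item The object $P^-$ is the indecomposable projective labelled by the last upper domino. For upper $\la$, composition with $p\colon Q^-\to P^-$ is a bijection $\Hom(P^-,\De^-(\la))\to\Hom(Q^-,\De^-(\la))$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $J_1=\Hom(G^-,P^-)\subset\Gamma/(y_1^{\ell_1})$.

{\bf The map $J\to J_1$ is onto.} Let $a$ be the value of $\phi$ on lower dominoes. Then $P^-\in\cD^-_{>a}$, and $Q^-/P^-$ is right orthogonal to $\cD^-_{>a}$. The labels with $\phi>a$ form an ideal for $\cC^+$. So the costandard filtration of $Q^+$ gives a subobject in $\cD^+_{>a}$ whose quotient is right orthogonal to $\cD^+_{>a}$. Such triangles are unique, and $\Theta Q^-\cong Q^+[-1]$. Thus $\Theta P^-$ is concentrated in degree $1$, and
\[
\Hom(Q_{01}[-1],\Theta_0P^-)\cong\Hom(G^+[-2],\Theta P^-)=0.
\]
Now apply $\Hom(-,\Theta_0P^-)$ to the triangle $Q_{01}[-1]\to Q_{10}[-1]\to Z$.

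{\bf The ideal $J$ is not contained in $(y_1)$.} If it were, $y_1^{\ell_1-1}$ would kill $J_1$. Write $E'=E_0^{(\ell_0+1)}$, so that $J_1=\pi E'P^-$. Here $y_1$ acts as the dot on the strand of residue $1$, because that dot commutes with $\Theta_0$. Comparing classes gives $E'Q^-\cong(F_1\vac)^{\oplus2}$. Each of $E'P^-$ and $E'(Q^-/P^-)$ contains each of the $\ell_1$ standard objects of this weight once. By Corollary~\ref{cor:faithful}(1) and Lemma~\ref{lem:family}(2), we would have $E'P^-\subset M_{\ell_1-1}^{\oplus2}$. Then $E'(Q^-/P^-)$ would map onto two copies of the lowest standard object, which is absurd.

{\bf Proof of (1) and (2).} The algebra $\Gamma$ is spanned by $1$ and $u$ over $\C[y_1]$. So $J$ contains an element $p=u-f(y_1)$ with $f(0)=0$. Hence $\Gamma/J=\C[y_1]/(y_1^\ell)$. This determines $f$ modulo $y^\ell$, and shows that $y^\ell$ divides $f^2$. Next,
\[
\Gamma/(p)=\C[y]/\big(f^2,(y+f)^{\ell_0}y^{\ell_1}\big),
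\]
a local ring. The second generator vanishes to order exactly $\ell$, unless $\ell_0>0$ and $f'(0)=-1$. In that case the first has order $2$, which forces $\ell=2$. So $\dim\Gamma/(p)=\ell$ and $J=(p)$. Since $J\to J_1$ is onto, every map from $Q^-\oplus G^-$ to $P^-$ factors through $p$. This is (2).

{\bf Proof of (3).} By (2) and Corollary~\ref{cor:faithful}(1), $\Hom(P^-,\De^-(\la))$ embeds in $\Hom(Q^-,\De^-(\la))$. So it is zero for pairs and at most one-dimensional for dominoes. It is zero for lower dominoes because of the order. Thus its dimension is at most $(P^-:\De^-(\la))$. On the other hand, $Q_n$ is injective with equal standard and costandard multiplicities, so
\[
\dim\Hom(P^-,Q_n)=\sum_\la(P^-:\De^-(\la))\,(Q_n:\De^-(\la)).
\]
By Lemma~\ref{lem:count} all our bounds are equalities, and $\Hom(P^-,-)$ is exact on $\cC^\De$. So the projective cover of $P^-$ splits. By (2), $P^-$ is indecomposable, and its label must be the least among its factors.
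\end{proof}

\begin{definition}
The {\bf invariant} $f(\cC)$ is the element $f$ of Proposition~\ref{prop:J}.
\end{definition}

\subsection{The invariant is complete}

Put $V=E_0^{(\ell_0)}P^-$, a projective of weight $\omega$. It will do the job that the permutation module does in \cite[Thm.~2.3]{We1}.

\begin{proposition}\label{prop:ext1}
If $L\in\cC_2$ is singular and $\Hom(V,L)=0$, then $\Ext^1(L,\cC^\De)=0$.
\end{proposition}
\begin{proof}
We may assume that $L$ has weight $\omega$. Let $\mu$ be the label of $L^-=F_0^{(\ell_0)}L$. We have $\Hom(P^-,L^-)=0$ by hypothesis, and $\Hom(Q^-,L^-)=0$ because $\pi L=0$. Since $Q^-$ is the indecomposable projective labelled by the last lower domino, $\mu$ is not the last element of either class.

Suppose the claim fails. As in the proof of Theorem~\ref{thm:vanishing}, $\Ext^1(L^+,\De^+(\la))\neq0$ for some $\la$. Apply Proposition~\ref{prop:chambers} in the opposite direction, to $\Theta'=\Theta_0\Theta_1$. By part (3), $\la$ is a domino and $L^-$ embeds in the lowest cohomology $H^1\Theta'\De^+(\la)$. By part (2), $\mu$ lies in the class of $\la$. By part (1), $L(\mu)$ embeds in $\De(\la)$ in the subquotient of $\cC^-$ attached to this class.

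The composite $\De(\mu)\to L(\mu)\to\De(\la)$ comes from a nonzero map $g\colon\De^-(\mu)\to\De^-(\la)$. The simple object labelled by the last element of the class does not occur in the image of $g$. So $\Hom(Q^-,g)=0$: this is immediate for the lower class, and follows from Proposition~\ref{prop:J}(3) for the upper one. But $\pi g\neq0$, so $\Hom(G^-,g)\neq0$. Therefore $\la$ is a $1$-domino. Also $G^-\neq Q^-$, so $\ell_0\geq1$.

By Proposition~\ref{prop:chambers}(1), $\Theta[1]$ identifies the subquotients of $\cC^-$ and $\cC^+$ attached to our class, preserving labels. So $L(\mu)$ also embeds in $\De(\la)$ in the latter. Since $\ell_0\geq1$, everything above applies with the residues $0$ and $1$ exchanged. It shows that $\la$ is a $0$-domino, a contradiction.
\end{proof}

\begin{corollary}\label{cor:injective}
Fock categorifications with the same invariant are equivalent.
\end{corollary}
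\begin{proof}
By Proposition~\ref{prop:J}(2), the invariant determines $\pi V$. Apply Proposition~\ref{prop:compare} with $n=2$ and $Y=V$, and then Corollary~\ref{cor:degree2}.
\end{proof}

\section{Deformations}\label{sec:deformations}

\subsection{Lifting a categorification}

Let $R$ be a complete local Noetherian $\C$-algebra with residue field $\C$, and choose $h,z_1,\dots,z_\ell$ in its maximal ideal. Let $\tilde H_n$ be the deformed cyclotomic KLR algebra over $R$, as in \cite[\S 4]{We1}. The double crossing is now $\pm(u^2-h^2)$, and the cyclotomic polynomials are $g_i(y)=\prod_{s_m\equiv i}(y-z_m)$. These algebras are free and symmetric over $R$, and their modules carry a categorical action \cite{KK}. A {\bf Fock categorification over $R$} is defined as before, using these relations and highest weight categories over $R$ in the sense of \cite[\S 4.1]{Ro1}.

A {\bf lift} of a module is an $R$-free module of finite rank which reduces to it. We use three standard facts. A module $X$ with $\Ext^1(X,X)=\Ext^2(X,X)=0$ has a unique lift. Maps $X\to X'$ lift if $\Ext^1(X,X')=0$. If all maps between two lifts lift, then their $\Hom$ module is free and commutes with base change.

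The Rickard complexes are defined over $R$, and $Z$ has a unique lift. So Lemma~\ref{lem:Z} deforms to give
\[
\End(\tilde Q^-)=\tilde\Gamma:=R[y_0,y_1]/(g_0(y_0)g_1(y_1),u^2-h^2),\qquad\Hom(\tilde G^-,\tilde Q^-)=\tilde\Gamma/(g_1(y_1)).
\]

\begin{proposition}\label{prop:deform}
Let $\cC$ be a Fock categorification, and let $\tilde p\in\tilde\Gamma$ reduce to the generator $p$ of $J$. Assume that $\tilde\Gamma/(\tilde p)$ and $\tilde\Gamma/(\tilde p,g_1(y_1))$ are free over $R$. Then $\cC$ is the special fibre of a Fock categorification $\tilde\cC$ over $R$ in which
\begin{itemize}
\item $\Hom(\tilde Q^-,\tilde P^-)=(\tilde p)$, and
\item the dot acts by $z_m$ on $\pi\tilde\De(\la)$ when $\la$ is a single box in component $m$.
\end{itemize}
\end{proposition}
\begin{proof}
{\bf Lift in degrees one and two.} For each residue, list the components with that residue from left to right as $m_1,m_2,\dots$. Let $\tilde X_1$ be the sum of all the $\tilde H_1$-modules $R[y]/\prod_{k\leq r}(y-z_{m_k})$. It lifts the image of a projective generator of $\cC_1$, and all endomorphisms lift.

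By our hypotheses, $\tilde U=\tilde p\,\tilde Q^-$ is a lift of $\pi P^-$. The endomorphisms of $\pi P^-$ come from $\Gamma$, so they lift. Put $\tilde V=E_0^{(\ell_0)}\tilde U$.

A projective is determined by its standard multiplicities. Counting boxes, we find
\[
F_0P^-\cong F_0^{(\ell_0+2)}F_1\vac,\qquad E_0V\cong(F_1\vac)^{\oplus(\ell_0+1)},\qquad E_1V\cong(F_0\vac)^{\oplus(\ell_1+1)}.
\]
So $F_0\tilde U$ and $E\tilde V$ are projective Hecke modules. By the $\mathfrak{sl}_2$-relations, $F_0^{(\ell_0)}\tilde V$ is the sum of $\tilde U$ and a projective module. By adjunction, all endomorphisms of $\pi V$ lift to $\tilde V$.

{\bf Lift a quotient category.} Put $\tilde X_0=R$ and $\tilde X_n=F^{n-1}\tilde X_1\oplus F^{n-2}\tilde V$ for $n\geq2$. The commutation relations show that $E\tilde X_n\in\add\tilde X_{n-1}$. By adjunction and induction, all endomorphisms of the reduction of $\tilde X_n$ lift. So $\tilde B_n=\End(\tilde X_n)^\op$ is a flat deformation of an algebra $B_n$, and $\bigoplus\tilde B_n\mmod$ carries a categorical action. Its special fibre is a quotient $\rho\colon\cC\to\bigoplus B_n\mmod$. The kernel $\cN$ of $\rho$ is stable under $E$ and $F$.

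We claim that
\begin{equation}\label{eq:N}
\Ext^{\leq1}(\cN,\cC^\De)=0=\Ext^{\leq1}(\cC^\nabla,\cN).
\end{equation}
For $\Hom$, this is Corollary~\ref{cor:faithful}(1). Let $L\in\cN$ be simple and $X\in\cC^\De$. If $L$ is singular, use Theorem~\ref{thm:vanishing} or Proposition~\ref{prop:ext1}. If not, $FEL\to L$ is onto with kernel in $\cN$. So $\Ext^1(L,X)$ embeds in $\Ext^1(EL,EX)$, which vanishes by induction on the degree. The second equality is the first one for $\cC^\op$: by Proposition~\ref{prop:J}(3), the hypothesis of Proposition~\ref{prop:ext1} is a condition on the label of $L$.

{\bf Lift the tilting objects.} Let $T$ be a full tilting object of $\cC_n$. The two halves of \eqref{eq:N} combine, much as in the doubling of dominant dimension in \cite{FK}. The cone $C$ of $T\to R\rho_*\rho T$ has cohomology in $\cN$, and by the first equality it lies in degrees $\geq1$. By the second, $\Hom(T,C[j])=0$ for $j\leq2$. Hence
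\[
\End(\rho T)=\End(T),\qquad\Ext^1(\rho T,\rho T)=\Ext^2(\rho T,\rho T)=0.
\]
So $\rho T$ has a unique lift $\tilde T$, and $\End(\tilde T)$ is a flat deformation of $\End(T)$. By uniqueness of lifts, the categories $\add\tilde T$ are preserved by $E$ and $F$.

{\bf Lift the category.} A projective generator of $\cC_n$ is a tilting complex in $K^b(\add T)$. By \cite{Ric}, it lifts uniquely to $K^b(\add\tilde T)$, and the opposite endomorphism algebra $\tilde A_n$ of the lift is a flat deformation. By uniqueness, $E$ and $F$ preserve the summands of these lifts. Thus they act on $\tilde\cC=\bigoplus\tilde A_n\mmod$ through bimodules which are projective on both sides.

Each $\De(\la)$ has a unique lift $\tilde\De(\la)$. We have $\End\tilde\De(\la)=R$, and $\Hom(\tilde\De(\la),\tilde\De(\mu))=0$ unless $\la\leq\mu$. Let $\tilde X$ lift an object $X\in\cC^\De$, and let $\la$ be maximal among its factors. Since $\Ext^1(\De(\la),X)=0$, an admissible embedding $\De(\la)\to X$ lifts, with $R$-free cokernel. By induction, $\tilde X$ is filtered by the $\tilde\De(\mu)$ with the same multiplicities as $X$. Applying this to projectives, to $E_i\tilde\De(\la)$ and to $F_i\tilde\De(\la)$ shows that $\tilde\cC$ is a Fock categorification over $R$.

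Finally, $\rho$ sends $P^-$ and the projectives of degree one to projective modules, which lift uniquely. So $\pi$ sends their lifts to $\tilde U$ and to the summands of $\tilde X_1$. The latter gives the claim about dots. The former shows that $\Hom(\tilde Q^-,\tilde P^-)$ and $(\tilde p)$ have the same annihilator in the symmetric algebra $\tilde\Gamma$. Both are $R$-summands, so they are equal.
\end{proof}

\subsection{Existence}

\begin{lemma}\label{lem:zero}
The invariant of $T^\vartheta\mmod$ is $0$.
\end{lemma}
\begin{proof}
This category deforms over $\C[[h,z_1,\dots,z_\ell]]$, and generically the dots act by the usual deformed contents \cite[\S\S 2.6, 4.2]{We1}. In every component these change by the same amount $\pm h$ when the position increases by $\kappa$. So $u$ takes the same value, say $h$, on all lower dominoes. Then $u-h\in\Hom(\tilde Q^-,\tilde P^-)$, and $u\in J$.
\end{proof}

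\begin{proposition}\label{prop:exist}
Let $f\in\C[y]/(y^\ell)$ have square zero. If $\ell=2$, assume that $f=ty$ with $t$ zero or transcendental. Then there is a Fock categorification with invariant $f$, and it has the same decomposition numbers as $T^\vartheta$.
\end{proposition}
\begin{proof}
If $f=0$, use Lemma~\ref{lem:zero}; this covers $\ell=1$. Suppose $\ell\geq3$, so that $y^2$ divides $f$. Apply Proposition~\ref{prop:deform} to $T^\vartheta\mmod$ with $R=\C[[t]]$, $h=z_m=0$ and $\tilde p=u-t^{-1}f(ty_1)$. The two quotients are $R[y_1]/(y_1^\ell)$ and $R[y_1]/(y_1^{\ell_1})$, so the hypotheses hold.

The algebra $T^\vartheta$ and its categorical action are graded, with dots in degree $2$. Give $t$ degree $-2$. Then $\tilde p$ is homogeneous, and every lift in the proof of Proposition~\ref{prop:deform} can be chosen graded. Structure constants in homogeneous bases are monomials in $t$, so $\tilde\cC$ is defined over $\C[t]$. Its fibre at $t=1$ is a Fock categorification with invariant $f$.

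The basic algebra of $T^\vartheta$ is non-negatively graded, with degree zero part spanned by the primitive idempotents \cite[\S\S 5.5, 6]{We1}. Lift a homogeneous basis containing these idempotents. A product of basis vectors of degrees $d$ and $d'$ involves only basis vectors of degree $\geq d+d'$. So those of positive degree span a nilpotent ideal. Hence the lifts of the $P(\la)$ stay indecomposable at $t=1$, and the decomposition numbers do not change.

If $\ell=2$, take $\tilde p=u-ty_1$ with $t$ in degree $0$. The same argument gives a Fock categorification over an algebraic closure of $\C((t))$, with invariant $ty$ and unchanged decomposition numbers. This field is isomorphic to $\C$ by a map sending $t$ to any chosen transcendental number.
\end{proof}

With Corollaries~\ref{cor:degree2} and~\ref{cor:injective} and \cite[Thm.~B]{We1}, this proves Theorem~\ref{consequences}(1). It also proves Theorem~\ref{main}(1) for $\ell\neq2$.

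\begin{example}\label{ex:level2}
Let $\ell=\ell_1=2$ and $f=ty$. The Hecke algebra in weight $\omega$ is $\Gamma=\C[y_1,u]/(y_1^2,u^2)$. It is the endomorphism algebra of the only indecomposable projective-injective object of $\cC_\omega$. The four indecomposable projectives map to
\[
\Gamma,\qquad\Gamma/(y_1),\qquad\Gamma/(u+ty_1),\qquad\C.
\]
The ideal $(u+ty_1)$ has square zero only for $t=0$. So for $t\neq0$, the block $\cC_\omega$ is not equivalent to the corresponding block of category $\cO$, even as an abelian category.
\end{example}

\section{Level two}\label{sec:level2}

Now let $\ell=2$. It remains to decide for which $t_0\in\C$ the invariant $t_0y$ occurs.

\subsection{Twisted contents}

Let $R=\C[[t-t_0,z]]$, and put $\eta_1=z$ and $\eta_2=-z$. We use the parameters
\begin{equation}\label{eq:params}
h=tz,\qquad z_m=\begin{cases}\eta_m&s_m\text{ odd},\\(1+t)\eta_m&s_m\text{ even},\end{cases}\qquad\tilde p=u-ty_1.
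\end{equation}
Modulo $\tilde p$, the relations of $\tilde\Gamma$ become $(1+t)^{\ell_0}(y_1^2-z^2)$ and $t^2(y_1^2-z^2)$. So $\tilde\Gamma/(\tilde p)=R[y_1]/(y_1^2-z^2)$, and $g_1(y_1)$ divides $y_1^2-z^2$. Thus the hypotheses of Proposition~\ref{prop:deform} hold.

Number the diagonals of each component consecutively by integers $k$, so that the lower domino has its $1$-box on diagonal $0$ and its $0$-box on diagonal $1$. Position is an affine function of $k$, with the same slope $\pm\kappa$ in both components. For a box $b$ on diagonal $k$ of component $m$, put
\[
\ct(b)=(1+tk)\eta_m.
\]
These are the usual deformed contents, but with one component transposed.

\begin{lemma}\label{lem:content}
Let $\tilde\cC$ come from Proposition~\ref{prop:deform} with the parameters \eqref{eq:params}, over $R$ or a domain containing it. Then the dot acts on the factor $\tilde\De(\nu+b)$ of $F\tilde\De(\nu)$ by $\ct(b)$.
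\end{lemma}
\begin{proof}
The algebras $\tilde H_n$ are cyclotomic Hecke algebras \cite[\S 4.2]{We1}, and over the fraction field they are split semisimple by \cite{Ari}. Their simple modules are labelled by bipartitions, with the usual branching rule and contents. By counting, the $\pi\tilde\De(\la)$ become these simple modules. This gives a second labelling with the same branching rule. The two differ by an automorphism of the square of Young's lattice, so by exchanging or transposing components.

It is therefore enough to check the claim on single boxes and on one domino in each component. For single boxes it is part of Proposition~\ref{prop:deform}. The lower dominoes give the two zeros of $\tilde p$, which are $(y_0,y_1)=((1+t)\eta_m,\eta_m)$, as required.
\end{proof}

\subsection{The missing values}

\begin{proposition}\label{prop:missing}
If $t_0=1/n$ for a nonzero integer $n$, then no Fock categorification has invariant $t_0y$.
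\end{proposition}
\begin{proof}
Suppose one does. Deform it over $R$, and base change to $\C((z))$ by $t\mapsto t_0$. The result is a highest weight category for weighted dominance order. Diagonal $k$ of the first component and diagonal $-2n-k$ of the second now have the same residue and the same content. The difference of their positions is a non-constant affine function of $k$ with no integer zero. Choose $k$ so that it changes sign between $k$ and $k+1$, and call the two contents $c$ and $c'$.

Choose $\nu$ so that each component $m$ has an addable box $b_m$ on its diagonal of content $c$, after which a box $b_m'$ on the adjacent diagonal of content $c'$ becomes addable. By the choice of $k$, the two bipartitions $\la_m=\nu+b_m+b'_m$ are incomparable. Say $b_1$ is left of $b_2$; the other case is symmetric.

Let $F_c$ and $F_{c'}$ be the generalized eigenspaces of the dot on the two functors $F_i$ concerned. By Lemma~\ref{lem:content}, $F_c\De(\nu)$ has factors $\De(\nu+b_1)$ and $\De(\nu+b_2)$, and $F_{c'}\De(\nu+b_m)=\De(\la_m)$.

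By Lemma~\ref{lem:family}(2) and semicontinuity, the degree of the minimal polynomial of the dot on $F_i\De(\nu)$ is the number of addable $i$-boxes. So $y-c$ is nonzero on $F_c\De(\nu)$, and gives a nonzero map $g\colon\De(\nu+b_2)\to\De(\nu+b_1)$. The coefficient of $[\De(\la_2)]$ in $[F_{c'}L(\nu+b_2)]$ is $1$, because $b_2'$ is the only removable box of $\la_2$ with its residue and content. So $F_{c'}$ does not kill the image of $g$. Thus $F_{c'}g$ is a nonzero map $\De(\la_2)\to\De(\la_1)$, which contradicts incomparability.
\end{proof}

\subsection{The remaining values}

Assume now that $t_0\neq0$ and that $1/t_0\notin\Z$. We shall build the category over $R$ by extending it across the closed point.

The contents of two different diagonals of the same residue differ by $z$ times a unit. By Ariki's criterion \cite{Ari}, $\tilde H_n$ therefore becomes a product of matrix algebras after localizing at any prime not containing $z$.

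To treat the prime $(z)$, let $K\cong\C$ be an algebraic closure of $\C((t-t_0))$, and put $O=K[[z]]$. This ring is faithfully flat over $R_{(z)}$. By Proposition~\ref{prop:exist}, there is a Fock categorification over $K$ with invariant $ty$. Let $\cC_O$ be its deformation over $O$ with the parameters \eqref{eq:params}. The functor $\pi$ is an equivalence generically, and is faithful on standardly filtered objects of the special fibre. So it is fully faithful on $\cC_O^\De$; see \cite[Prop.~4.42]{Ro1} and \cite[2.18]{RSVV}.

Let $\cG_n$ be the category of $R$-free $\tilde H_n$-modules $X$ of finite rank with $X\otimes O\in\pi(\cC_O^\De)$. We make it an exact category using the short exact sequences which, after base change, come from exact sequences in $\cC_O^\De$. The functors $E,F$ are exact on $\bigoplus\cG_n$. Its $\Hom$ modules are reflexive, and hence free, as $R$ is regular of dimension two. Its $\Ext^1$ modules embed in those over $\tilde H_n$, so they are finitely generated.

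A {\bf Specht lattice} $S(\la)$ is an object of $\cG_n$ with $S(\la)\otimes O\cong\pi\De_O(\la)$. It is unique if it exists: given two, a generator of the maps between them is an isomorphism in codimension one, and so an isomorphism. We also have
\begin{equation}\label{eq:extS}
\Ext^1_{\cG}(S(\la),S(\mu))=0\quad\text{unless }\la<\mu.
\end{equation}
Indeed, if $\la\not<\mu$, an extension $X$ splits at every prime of height one. So the evaluation map to $X$ from $\bigoplus_{\xi\in\{\la,\mu\}}S(\xi)\otimes\Hom(S(\xi),X)$ is an isomorphism in codimension one. It is therefore an isomorphism, and $X$ splits.

Let $\cF_n\subset\cG_n$ be the extension closure of the Specht lattices. Fix a total order refining dominance. Any torsion-free module $X$ has a filtration by saturated submodules $X_{\geq\mu}$, cut out by its generic isotypic components; call the graded pieces $\gr_\mu X$. By \eqref{eq:extS}, an object $X$ of $\cG_n$ lies in $\cF_n$ if and only if each nonzero $\gr_\mu X$ has the form $S(\mu)\otimes V_\mu$ with $V_\mu$ free. In particular, $\cF_n$ is closed under summands.

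\begin{lemma}\label{lem:sub}
Let $X\in\cF_n$, and let $X'\subset X$ be a saturated submodule such that $X'\otimes O$ comes from an admissible subobject. Let $V'_\mu\subset V_\mu$ be the saturated submodule determined generically by $\gr_\mu X'$. If every $V'_\mu$ is a summand, then $X'$ and $X/X'$ lie in $\cF_n$, with multiplicity spaces $V'_\mu$ and $V_\mu/V'_\mu$.
\end{lemma}
\begin{proof}
The map $S(\mu)\otimes V_\mu/V'_\mu\to\gr_\mu(X/X')$ is an isomorphism in codimension one. Its source is free and its target is torsion-free, so it is an isomorphism. Thus $X\to X/X'$ is onto on graded pieces, and $\gr_\mu X'=S(\mu)\otimes V'_\mu$.
\end{proof}

\begin{lemma}\label{lem:Specht}
All Specht lattices exist. The objects $F_iS(\la)$ and $E_iS(\la)$ lie in $\bigoplus\cF_n$.
\end{lemma}
\begin{proof}
Assume this for everything in degrees below $n$. Fix $\nu$ of size $n-1$, and let $M_r\subset F_iS(\nu)$ be the saturated submodule with generic factors $\nu+b_1,\dots,\nu+b_r$. By the commutation relations, $X=E_jF_iS(\nu)$ lies in $\cF_{n-1}$. We claim that Lemma~\ref{lem:sub} applies to each $E_jM_r\subset X$.

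Granting this, the lemma also applies to $E_jM_{r-1}\subset E_jM_r$, so $E_j(M_r/M_{r-1})\in\cF_{n-1}$ for all $j$. In particular $M_r/M_{r-1}$ is free over $R$, so it is a Specht lattice $S(\nu+b_r)$. This completes the induction.

All the multiplicity spaces of $X$ have rank at most one, except for $V_\nu$ when $j=i$. So this is the only case to check. Let $\nu_0$ be the smallest member of the $i$-family of $\nu$. Number its addable $i$-boxes $1,\dots,m$ from left to right, let $c_1,\dots,c_m$ be their contents, and let $\nu$ correspond to the subset $A$. The functor
\[
\bV=\bigoplus_v\Hom(F_i^{(v)}S(\nu_0),-)
\]
sends Specht lattices in the family to free modules of rank one. By \eqref{eq:extS}, it is exact on the objects of $\cF_{n-1}$ which they filter. So we may compute $V_\nu$ and $V'_\nu$ after applying $\bV$.

Now $E_iS(\nu_0)=0$ and $\End S(\nu_0)=R$. Thus $S(\nu_0)$ generates the minimal $\mathfrak{sl}_2$-categorification over $R$ with parameters $c_1,\dots,c_m$ \cite{Ro2}. This is given by the equivariant cohomology of Grassmannians, and $\bV$ intertwines $E_i,F_i$ with the cohomology of two-step flag varieties. Hence
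\[
\bV(X)=R[y,y']\Big/\Big(\prod_{a\notin A}(y-c_a),\ (y'-y)\prod_{d\in A}(y'-c_d)\Big).
\]
Generically, this is the ring of functions on the points $(c_a,c_d)$ with $a\notin A$ and $d\in A\cup\{a\}$. Such a point corresponds to adding $a$ and then removing $d$, and has label $(A\cup\{a\})\setminus\{d\}$. The elements
\[
e_{a,d}=\prod_{a'\notin A,\ a'>a}(y-c_{a'})\prod_{d'\in A,\ d'<d}(y'-c_{d'})\cdot\begin{cases}y'-y&a<d,\\1&a\geq d\end{cases}
\]
form an $R$-basis, since for fixed $a$ the factors involving $y'$ are monic of degrees $0,\dots,|A|$.

Suppose $e_{a,d}$ is nonzero at $(c_{a'},c_{d'})$. Then $a'\leq a$, and either $d'\in A$ and $d'\geq d$, or $d'=a'$ and $d\leq a$. In both cases the label of $(a',d')$ dominates that of $(a,d)$. Comparing ranks, we see that every $\bV(E_iM_r)$ and every $\bV(X_{\geq\mu})$ is spanned by a subset of this one basis. So $V'_\nu$ is a summand of $V_\nu$.
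\end{proof}

\begin{proposition}\label{prop:remaining}
If $t_0\neq0$ and $1/t_0\notin\Z$, there is a Fock categorification with invariant $t_0y$.
\end{proposition}
\begin{proof}
We use the standardization of Dlab and Ringel \cite{DR}. Start with $S(\la)$ and run through the $\mu>\la$ in increasing order. At each step, replace the current object $X$ by its extension by copies of $S(\mu)$ along generators of $\Ext^1_\cG(X,S(\mu))$. By \eqref{eq:extS}, the result is projective in $\cF_n$.

Let $P_n$ be the sum of these projectives. The functor $\Hom(P_n,-)$ is exact and fully faithful on $\cF_n$, and its values are free over $R$. So $\End(P_n)^\op\mmod$ is a highest weight category over $R$, with standard objects $\Hom(P_n,S(\la))$.

By Lemma~\ref{lem:Specht}, the functors $E_i,F_i$ act on $\bigoplus\cF_n$. They are exact and biadjoint, so they preserve projectives. We obtain a Fock categorification over $R$ whose functor to Hecke modules is the forgetful functor on $\cF_n$. The ideal $\Hom(\tilde Q^-,\tilde P^-)$ is an $R$-summand of $\tilde\Gamma$, and it equals $(\tilde p)$ after base change to $O$. So it is $(\tilde p)$, and the special fibre has invariant $t_0y$.
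\end{proof}

Corollary~\ref{cor:injective}, Lemma~\ref{lem:zero} and Propositions~\ref{prop:missing} and~\ref{prop:remaining} complete the proof of Theorem~\ref{main}.

\end{document}
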